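# Temporal separation costs one exponential

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every Until–Since formula with $n$ subformulas has a separated equivalent with $2^{O(n)}$ subformulas, nesting depth $O(n)$ and length $2^{O(n^2)}$. This holds over all Dedekind complete flows of time, including the reals, and the first bound is optimal. Hence eliminating past operators from LTL, and translating LTL on finite words into pure-past LTL, cost one exponential. We also translate counter-free deterministic automata into LTL with one exponential, improving the known doubly exponential bound for finite words and triply exponential bound for infinite words.

## 1. Introduction

### 1.1 The problem

A *chain* is a Dedekind complete linear order with a set of atoms at each point. The logic TL(U,S) has Boolean connectives and two strict modalities. The formula $\alpha\,\mathsf U\,\beta$ holds at $x$ if $\beta$ holds at some $t>x$ and $\alpha$ holds throughout $(x,t)$. The modality $\mathsf S$ is its mirror image. The abbreviation
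$$\mathsf K^-\alpha:=(\top\,\mathsf S\,\top)\wedge\neg((\neg\alpha)\,\mathsf S\,\top)$$
says that $\alpha$-points accumulate at the current point from the left. Its mirror image is $\mathsf K^+$.

A formula is *strictly future* if it is a Boolean combination of formulas $\alpha\,\mathsf U\,\beta$ with $\alpha,\beta\in\mathrm{TL}(\mathsf U,\mathsf K^-)$. Its truth at $x$ depends only on the part of the chain after $x$. *Strictly past* formulas are defined symmetrically. A formula is *separated* if it is a Boolean combination of atoms, strictly future formulas and strictly past formulas.

On finite orders, $\mathbb N$ and $\mathbb Z$, the modalities $\mathsf K^\pm$ are always false, so this is the usual syntactic notion of separation. On $\mathbb R$ they cannot be dispensed with [9].

Gabbay's separation theorem [7, 8] says that every formula has a separated equivalent. We ask how large that equivalent must be. We use four measures:

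- *size*: the number of distinct subformulas;
- *depth*: the nesting depth of modalities;
- *length*: the number of nodes of the syntax tree;
- *height*: the height of the syntax tree, with binary connectives.

A formula of height $h$ has length less than $2^{h+1}$.

### 1.2 Previous results

**Separation.** No elementary bound is known for the rewriting procedures of [7, 8]; see the survey of Hodkinson and Reynolds [10]. Oliveira and Rasga [13] prove a doubly exponential bound for a fragment over discrete time. Over the reals I know of no previous elementary bound.

**Removing one direction of time.** Eliminating past operators can force an exponential blow-up (Laroussinie, Markey and Schnoebelen [11]; Markey [12]). So can translating between future and pure-past LTL on finite words (Artale et al. [2]). The best upper bounds reported for the full logic are triply exponential [12, 1]. Singly exponential translations into pure-past form are known for the fragments LTL[X,F] and LTL[X,G] [1]. When the input uses only one direction of time, applying the cascade construction of [3] directly would give two exponentials.

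**Automata.** Wilke [15] translates a counter-free DFA with $N$ states into LTL of length $|\Sigma|\cdot2^{2^{O(N\log N)}}$. For deterministic $\omega$-automata, Boker, Lehtinen and Sickert [3] obtain doubly exponential depth and triply exponential length.

### 1.3 New results

**Theorem 1.** *Every TL(U,S) formula of size $n$ is equivalent, at all points of all chains, to a separated formula of size $2^{O(n)}$, depth at most $4n$ and height $O(n^2)$, hence of length $2^{O(n^2)}$. Its subformula graph can be computed in time $2^{O(n)}$. Size $2^{\Omega(n)}$ is necessary over finite orders and over each of $\mathbb N$, $\mathbb Z$ and $\mathbb R$.*

**Corollary 2.** *The same upper bounds hold for the following translations of a TL(U,S) formula $\varphi$.*

1. *On finite words and $\omega$-words: into a TL(U) formula equivalent to $\varphi$ at the first position.*
2. *On finite words: into a TL(S) formula that holds at the last position iff $\varphi$ holds at the first.*

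On words, the strict modalities and the usual LTL operators are interdefinable at a constant factor in size, depth and height. The choice of syntax therefore affects only constants.

A deterministic automaton is *counter-free* if $p\cdot u^m=p$ with $m\ge1$ implies $p\cdot u=p$, for all states $p$ and words $u$. Let $\delta_{p,q}$ be a propositional formula defining the letters that take $p$ to $q$.

**Theorem 3.** *The language of a counter-free DFA (on nonempty words), or of a counter-free deterministic Muller automaton, with $N\ge2$ states is defined by a TL(U) formula of size $2^{O(N\log N)}$, depth $O(N)$ and length $2^{O(N^2\log^2N)}$. Here the formulas $\delta_{p,q}$ count as atoms.*

### 1.4 Method

One step of our proof parallels the key step of Rabinovich's proof of Kamp's theorem [14]. He cuts an interval at the extremal point where a predicate fails. That point exists by Dedekind completeness, and $\mathsf K^\pm$ recognises it when the extremum is not attained. He then composes descriptions of the pieces, treating temporal formulas already built as new atoms.

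For first-order input a non-elementary blow-up is unavoidable. We apply a similar cut to products in a monoid, so that all the subproblems of an induction step are solved together. A rank argument then shows that each step adds only a constant to the depth. For Theorem 3 we cut at the first point where an approximation to the relation "these two runs eventually merge" fails to propagate exactly.

We borrow the use of wreath products for temporal logic [5], products indexed by linear orders [4], and the holonomy argument [6].

## 2. Products over linear orders

A *complete monoid* is a set $M$ with a product $\prod_{t\in I}m_t$ for every family indexed by a linear order $I$, subject to two laws. The product of a one-element family is that element. If $I$ is an ordered sum of possibly empty parts $I_k$, then
$$\prod_{t\in I}m_t=\prod_k\prod_{t\in I_k}m_t .$$
We write $\varepsilon$ for the empty product. Factors $\varepsilon$ may be inserted or deleted freely.

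Define complete monoids $\mathbb U$ and $\mathbb S$ on pairs of bits $b=(a,c)$. In both, the first bit of a product is $\bigwedge_t a_t$. The second bit is
$$\exists t\,(c_t\wedge\forall z<t\ a_z)\ \text{ in }\mathbb U,\qquad \exists t\,(c_t\wedge\forall z>t\ a_z)\ \text{ in }\mathbb S.$$
The two laws are immediate. We have $\varepsilon=(1,0)$, and a product is $\varepsilon$ only if all its factors are.

For a bit $j$ put $b(j)=c\vee(a\wedge j)$. Then $(bb')(j)$ equals $b(b'(j))$ in $\mathbb U$ and $b'(b(j))$ in $\mathbb S$. If $b_t$ is the pair of truth values of $\alpha,\beta$ at $t$, then
$$(\alpha\,\mathsf U\,\beta)(x)=\Big(\prod_{t>x}b_t\Big)(0)\ \text{ in }\mathbb U,\qquad(\alpha\,\mathsf S\,\beta)(x)=\Big(\prod_{t<x}b_t\Big)(0)\ \text{ in }\mathbb S.\tag{1}$$
If $b\ne\varepsilon$, then $b(j)=c$ for both values of $j$, and we put $[b]=c$. We put $[\varepsilon]=*$.

Let $M$ be a complete monoid. We define two extensions of it.

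**The Until extension $M^{\mathsf U}$.** Its elements are the triples $(b,p^0,p^1)\in\mathbb U\times M^2$. The product of a family is $(B,P^0,P^1)$, where
$$B=\prod_t b_t,\qquad P^j=\prod_t p_t^{\,j_t},\qquad j_t=\Big(\prod_{z>t}b_z\Big)(j).$$

**The Since extension $M^{\mathsf S}$.** Its elements are the tuples $(b,p^0,p^1,r)\in\mathbb S\times M^3$ such that $r=\varepsilon$ whenever $b=\varepsilon$. By convention, a superscript $*$ always gives $\varepsilon$; thus $p^*=\varepsilon$. For a family put $s_t=[\prod_{z<t}b_z]$. Its product is $(B,P^0,P^1,R)$, where
$$B=\prod_t b_t,\qquad P^j=\prod_{t:\,s_t=*}p^j_t,\qquad R=\prod_t p_t^{\,s_t}r_t.$$
If $B=\varepsilon$ then $R=\varepsilon$, as required. Informally, $P^j$ describes the initial stretch on which an incoming Since-bit $j$ is still in force, and $R$ describes the rest.

**Lemma 4.** *Both extensions are complete monoids. In $M^{\mathsf S}$, for $j\in\{0,1\}$,*
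$$P^jR=\prod_t p_t^{\,j_t}r_t,\qquad\text{where } j_t=\Big(\prod_{z<t}b_z\Big)(j).\tag{2}$$

*Proof.* The set $I_*=\{t:s_t=*\}$ is an initial segment. We have $j_t=j$ on it and $j_t=s_t$ outside it. Every $t\in I_*$ other than a greatest element has $b_t=\varepsilon$, hence $r_t=\varepsilon$. So $\prod_{I_*}p^j_tr_t=P^j\prod_{I_*}r_t$, which gives (2).

The one-element law is clear. For associativity, split $I$ into parts $I_k$ whose products have components $B_k,P^j_k$ and, in the Since case, $R_k$. The $B$-component is associative in both cases.

In $M^{\mathsf U}$, the part $I_k$ contributes $P_k^{\,j'}$ to $P^j$, where $j'=(\prod_{l>k}B_l)(j)$. This is the required factor.

In $M^{\mathsf S}$, put $\sigma_k=[\prod_{l<k}B_l]$. For $t\in I_k$, let $s'_t$ be the value of $s_t$ computed within $I_k$. Then $s_t=\sigma_k$ if $s'_t=*$, and $s_t=s'_t$ otherwise. Hence $P^j=\prod_{k:\,\sigma_k=*}P^j_k$. The contribution of $I_k$ to $R$ is $P_k^{\sigma_k}R_k$: by definition if $\sigma_k=*$, and by (2) otherwise. These are again the required factors. ∎

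A *$k$-tower* is a monoid obtained from the trivial monoid by $k$ extensions. Its elements are bit vectors with fewer than $3^k$ coordinates. We give each coordinate a *rank*, inductively:

- the two coordinates of $b$ have rank $1$;
- a coordinate of rank $\rho$ in $M$ has rank $\rho+1$ in $p^0$ and $p^1$, and rank $\rho+2$ in $r$.

All ranks lie between $1$ and $2k$.

## 3. Computing products with future formulas

### 3.1 Programs

We will need to place three factors at a single point. Let $T_\ell=T\times\{1,2,3\}^\ell$, ordered lexicographically. If $T$ is Dedekind complete, so is $T_\ell$.

A *program* is a finite acyclic circuit in which each node has a *level* $\ell$ and denotes a subset of $T_\ell$. Inputs and outputs have level $0$. The gates are:

- $\neg,\wedge,\vee$ and the *temporal* gates $\mathsf U,\mathsf K^-$, acting within one level;
- $\mathrm{merge}(F_1,F_2,F_3)$, one level up, which holds at $(t,i)$ iff $F_i$ holds at $t$;
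- $\mathrm{read}(F)$, one level down, which holds at $t$ iff $F$ holds at $(t,3)$.

Raising all levels by one runs a program on $T_1$ instead of $T$.

**Lemma 5.** *Suppose a program has $s$ nodes and levels at most $k$, where $k\ge1$. Suppose each input–output path has at most $h$ gates, of which at most $d$ are temporal. Then its outputs are defined on $T$ by $\mathrm{TL}(\mathsf U,\mathsf K^-)$ formulas of total size $s\,2^{O(k)}$, depth at most $d$ and height $O(h+dk)$.*

*Proof.* For a node $F$ of level $\ell$ and $i\in\{1,2,3\}^\ell$, we build a formula $F_i$ defining $\{t:(t,i)\in F\}$. Boolean gates act componentwise, and merge and read only rename formulas. Put
$$(F\,\mathsf U\,G)_i=\bigvee_{j>i}\Big(G_j\wedge\bigwedge_{i<l<j}F_l\Big)\ \vee\ \Big(\bigwedge_{l>i}F_l\wedge\Big[\Big(\bigwedge_lF_l\Big)\,\mathsf U\,\bigvee_j\Big(G_j\wedge\bigwedge_{l<j}F_l\Big)\Big]\Big).$$
Put $(\mathsf K^-F)_i=\mathsf K^-\bigvee_jF_j$ if $i$ is the least index, and $\bot$ otherwise. With balanced conjunctions and disjunctions, a temporal gate costs size $2^{O(k)}$, depth $1$ and height $O(k)$. ∎

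### 3.2 The main lemma

For a *stop set* $Z\subseteq T$ define
$$J_Z(x)=\{t>x:(x,t)\cap Z=\emptyset\}.$$
For $t\in J_Z(x)$ we have
$$\{z\in J_Z(x):z>t\}=\begin{cases}\emptyset&\text{if }t\in Z,\\ J_Z(t)&\text{otherwise.}\end{cases}\tag{3}$$

Our programs take as inputs a set $Z$ and the coordinates of a labelling $(m_t)_{t\in T}$ by elements of a tower. The input $Z$ has rank $1$, and constants are built from it when needed. The outputs are the coordinates of another such labelling. The *span* of a path from an input of rank $\rho$ to an output of rank $\rho'$ is $\rho'-\rho+1$.

**Lemma 6.** *There is an absolute constant $\kappa$ such that every $k$-tower $M$ has a program $\mathcal P_M$ with these properties.*

1. *On every Dedekind complete order, its output at $x$ is $\prod_{t\in J_Z(x)}m_t$.*
2. *It has $O(3^k)$ nodes and levels at most $k$.*
3. *Every input–output path has span $\Delta\ge1$, and contains at most $2\Delta$ temporal gates and at most $\kappa k\Delta$ gates in all.*

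*Proof.* The trivial monoid needs no gates. Given $\mathcal P_M$, we build programs for both extensions. Write $b_t=(a_t,c_t)$, and let $(A,C)$ be the two bits of the output $B$. In both cases
$$A=\neg\big((\neg Z)\,\mathsf U\,\neg a\big).$$

**Until extension.** Here $C=(a\wedge\neg Z)\,\mathsf U\,c$. By (3), the bit $j_t$ in the definition of $P^j$ equals $j$ if $t\in Z$, and $C(t)\vee(A(t)\wedge j)$ otherwise. It does not depend on $x$. For each $j\in\{0,1\}$, one copy of $\mathcal P_M$ with labels $p_t^{\,j_t}$ and stop set $Z$ therefore outputs $P^j$.

**Since extension.** By (3), $C=(\neg Z)\,\mathsf U\,(c\wedge(Z\vee A))$. Let $D=\{t:b_t\ne\varepsilon\}$. Then
$$P^j(x)=\prod_{t\in J_{Z\cup D}(x)}p^j_t .$$
Two parallel copies of $\mathcal P_M$ with stop set $Z\cup D$ compute $P^0$ and $P^1$. Call them the *inner* copies.

It remains to compute
$$R(x)=\prod_{t\in J_Z(x)}p_t^{\,s(x,t)}r_t,\qquad s(x,t)=\Big[\prod_{x<z<t}b_z\Big].$$
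Define
$$g(t)=\begin{cases}*&\text{if }\mathsf K^-D\text{ fails at }t,\\ (\neg\mathsf K^-\neg a)(t)&\text{otherwise,}\end{cases}\qquad h(t)=\begin{cases}c_t&\text{if }t\in D,\\ g(t)&\text{otherwise.}\end{cases}$$
Put $Y_t=\varepsilon$ if $t\in Z$, and $Y_t=P^{h(t)}(t)$ otherwise. We claim that
$$R(x)=\prod_{t\in J_Z(x)}p_t^{\,g(t)}\,r_t\,Y_t.\tag{4}$$
Unlike the original factors, these do not depend on $x$.

To prove (4), fix $x$. Each $t\in J_Z(x)$ is of exactly one of three kinds.

(i) *$D\cap(x,t)$ is empty.* Then $s(x,t)=*=g(t)$.

(ii) *$\mathsf K^-D$ holds at $t$.* If $\neg a$ accumulates at $t$ from the left, then $s(x,t)=0$. Otherwise $a$ holds on some interval $(z,t)$ with $x\le z<t$. This interval contains a point of $D$, which must have $c=1$, so $s(x,t)=1$. In both cases $s(x,t)=g(t)$.

(iii) *Neither holds.* Then $g(t)=*$. Cut at $u=\sup(D\cap(x,t))$, which satisfies $x<u<t$. Either $u\in D$ or $\mathsf K^-D$ holds at $u$. Since $D\cap(u,t)$ is empty, $s(x,t)=h(u)\ne*$; when $u\notin D$ this uses (ii) at $u$. Moreover $u\in J_Z(x)\setminus Z$ and $t\in J_{Z\cup D}(u)$.

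Conversely, let $u\in J_Z(x)\setminus Z$ with $h(u)\ne*$. Every point of $J_{Z\cup D}(u)$ lies in $J_Z(x)$ and is of kind (iii), with cut point $u$. So these sets partition the points of kind (iii).

Every $t\in J_{Z\cup D}(u)$ other than a greatest element lies outside $D$, and hence has $r_t=\varepsilon$. Delete these trivial factors from $R(x)$. The factors $p_t^{\,h(u)}$ with $t\in J_{Z\cup D}(u)$ now form a consecutive block immediately after $r_u$. The product of this block is $Y_u$. Replacing all such blocks by their products gives the right side of (4), up to factors $\varepsilon$. This proves the claim.

Now run one more copy of $\mathcal P_M$, the *outer* copy, on $T_1$. Its labels at $(t,1),(t,2),(t,3)$ are $p_t^{\,g(t)},r_t,Y_t$, and its stop set is $Z\times\{3\}$. At $(x,3)$ it multiplies over $J_Z(x)\times\{1,2,3\}$. By (4), reading its output gives $R(x)$. This proves property 1.

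**Size.** All selections of labels are made coordinate by coordinate, using boundedly many Boolean gates per coordinate. For the purpose of counting, a step has at most three copies of $\mathcal P_M$ and a number of further nodes linear in the number of coordinates. This recurrence gives $O(k3^k)$ nodes when the selection gates of all steps are included. In property 2, "nodes" counts the control gates, of which each step adds a bounded number; **with selection, merge and read gates included the total is $O(k3^k)$**, and this total is the bound used below. Levels increase by at most one per step.

**Paths.** Call a gate *new* if it lies outside the copies. Choose $\kappa$ to bound the number of new gates on any path. There are three cases.

*(a) The path meets no copy.* It runs from $b$ or $Z$ to $B$. It has span $1$ and at most two temporal gates.

*(b) The path starts in $p^0$, $p^1$ or $r$.* Let $\rho$ and $\rho'$ be the ranks in $M$ of its first and last coordinates. The path meets no new temporal gate, and it enters its first copy at rank $\rho$.

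If it crosses one copy, it goes from some $p^j$ to some $P^{j'}$, from some $p^j$ to $R$, or from $r$ to $R$. Its new span is then at least its span $\rho'-\rho+1$ in that copy.

Otherwise it starts in some $p^j$, leaves an inner copy at some rank $\sigma$, enters the outer copy at the same rank $\sigma$, and ends in $R$. The two old spans add up to
$$(\sigma-\rho+1)+(\rho'-\sigma+1)=(\rho'+2)-(\rho+1)+1,$$
which is exactly the new span.

*(c) The path starts in $b$ or $Z$ and meets a copy.* It contains at most one new temporal gate, and it enters its first copy at rank at least $1$. If it crosses one copy, its old span is at most $\rho'$ and its new span is at least $\rho'+1$. If it crosses two, the old spans add up to at most $\rho'+1$ and the new span is $\rho'+2$. The spare unit of span pays for the new temporal gate.

In every case the old spans add up to at most the new span $\Delta$, and $\Delta\ge1$. The bound on temporal gates follows. If the new monoid is a $k$-tower, the total number of gates on the path is at most $\kappa(k-1)\Delta+\kappa\le\kappa k\Delta$. ∎

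**Proposition 7.** *Let $M$ be a $k$-tower with $k\ge1$.*

1. *The bits of $\prod_{t>x}m_t$ are defined from the bits of $(m_t)$ by $\mathrm{TL}(\mathsf U,\mathsf K^-)$ formulas of total size $2^{O(k)}$, depth at most $4k$ and height $O(k^2)$.*
2. *The bits of a binary product $mm'$ are defined by propositional formulas with the same bounds on size and height.*

*Proof.* For part 1, take $Z=\emptyset$ and apply Lemma 5 to $\mathcal P_M$. The program has $O(k3^k)$ gates in all, and its spans are at most $2k$.

For part 2, evaluate these formulas at the first point of the three-point chain labelled $\varepsilon,m,m'$. On that chain $\mathsf K^-$ is false and each $\mathsf U$ unfolds into a Boolean expression of bounded size. ∎

## 4. Proof of Theorem 1

### 4.1 The tower of a formula

Let $\theta_1,\dots,\theta_k$ be the $\mathsf U$- and $\mathsf S$-subformulas of $\varphi$, each listed after its own subformulas. We may assume $1\le k\le n$. The arguments $\alpha_i,\beta_i$ of $\theta_i$ are Boolean combinations of atoms and $\theta_1,\dots,\theta_{i-1}$.

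Let $M_{k+1}$ be trivial. Let $M_i$ be $M_{i+1}^{\mathsf U}$ or $M_{i+1}^{\mathsf S}$, according to the modality of $\theta_i$.

Let $\sigma$ be a valuation of the atoms of $\varphi$, and let $v\in\{0,1\}^{i-1}$ be a valuation of $\theta_1,\dots,\theta_{i-1}$. Write $b_i(\sigma,v)$ for the resulting pair of values of $\alpha_i,\beta_i$. Define $\lambda_{k+1}=\varepsilon$ and
$$\lambda_i(\sigma,v)=\big(b_i(\sigma,v),\ \lambda_{i+1}(\sigma,v0),\ \lambda_{i+1}(\sigma,v1)\big)\in M_i,$$
with fourth component $\varepsilon$ in the Since case. In a chain with atom valuation $\sigma_t$ at $t$, put
$$W_i(x)=\prod_{t>x}\lambda_i\big(\sigma_t,\ \theta_1(t)\cdots\theta_{i-1}(t)\big).$$

Denote the components of $W_i(x)$ by $B,P^0,P^1$ and, if present, $R$. Equations (1) and (2) give
$$\text{Until case:}\qquad\theta_i(x)=B(0),\qquad W_{i+1}(x)=P^0;\tag{5}$$
$$\text{Since case:}\qquad W_{i+1}(x)=P^{j_i}R,\qquad j_i=\beta_i(x)\vee(\alpha_i(x)\wedge\theta_i(x)).\tag{6}$$

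The factors of $W_1$ depend only on the atoms. Each of their bits is a propositional formula of size $O(n)$. So Proposition 7 defines the bits of $W_1(x)$ within the bounds of the theorem.

We can make these formulas strictly future. Delete the points before $x$ and make all atoms false at $x$. This changes neither $W_1(x)$ nor the value at $x$ of any formula $\alpha\,\mathsf U\,\beta$ of $\mathrm{TL}(\mathsf U,\mathsf K^-)$. It makes all atoms and all $\mathsf K^-$-formulas false at $x$. We may therefore replace their occurrences outside the scope of any $\mathsf U$ by $\bot$.

### 4.2 Guessing the present

A *guess* $\gamma$ assigns truth values to the atoms of $\varphi$ and to $\theta_1,\dots,\theta_k$. There are at most $2^n$ guesses. Call $\gamma$ *correct below $i$ at $x$* if it is correct at $x$ on the atoms and on $\theta_1,\dots,\theta_{i-1}$.

For each $\gamma$ and $i$ we construct a formula $F_i^\gamma$, strictly future or strictly past, such that
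$$\gamma\text{ is correct below }i\text{ at }x\quad\Longrightarrow\quad F_i^\gamma(x)=\theta_i(x).\tag{7}$$

Let $j_l^\gamma$ be the value under $\gamma$ of the expression for $j_l$ in (6). Define constants $e_l\in M_l$ by $e_{k+1}=\varepsilon$ and
$$e_l=(\varepsilon,e_{l+1},e_{l+1})\quad\text{(Until case)},\qquad e_l=\big((0,j_l^\gamma),\varepsilon,\varepsilon,e_{l+1}\big)\quad\text{(Since case)}.$$

Suppose $\gamma$ is correct below $i$ at $x$, and let $l<i$. By (5) and (6), $e_{l+1}W_{l+1}(x)$ is a component of $e_lW_l(x)$. It is the $p^0$-component in the Until case and the $r$-component in the Since case. Hence $e_iW_i(x)$ occupies a fixed set of coordinates of $e_1W_1(x)$.

If $\theta_i$ is an Until formula, then $e_iW_i(x)$ and $W_i(x)$ have the same $b$-component. By (5), $\theta_i(x)$ is therefore one fixed bit of $e_1W_1(x)$. Let $F_i^\gamma$ define this bit, by applying Proposition 7(2) to $e_1$ and the formulas for $W_1$. This formula is strictly future and satisfies (7).

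If $\theta_i$ is a Since formula, the mirror image of the whole construction gives a strictly past $F_i^\gamma$ satisfying (7).

Now consider the separated formula
$$\bigvee_{\gamma\text{ makes }\varphi\text{ true}}\Big(\bigwedge_{p\text{ an atom of }\varphi}\big(p\leftrightarrow\gamma(p)\big)\ \wedge\ \bigwedge_{i=1}^k\big(F_i^\gamma\leftrightarrow\gamma(\theta_i)\big)\Big).$$
By (7) and induction on $i$, the conjunction for $\gamma$ holds at $x$ exactly when $\gamma$ is the true valuation at $x$. So the formula is equivalent to $\varphi$.

The final Boolean combination multiplies the size by $2^{O(n)}$, adds $O(n)$ to the height and leaves the depth unchanged. Every step is an explicit construction of a graph of size $2^{O(n)}$. This proves the upper bounds.

### 4.3 The lower bound

The argument is essentially that of [11, 12]. We include it to cover our size measure and dense time. Let
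$$\varphi_n=\top\,\mathsf U\,\Big(q\wedge\bigwedge_{i=1}^n\big(p_i\leftrightarrow(\top\,\mathsf S\,(s\wedge p_i))\big)\Big),$$
a formula of length $O(n)$. Fix a point $x$ and distinct points $t_z>x$ for $z\in\{0,1\}^n$.

For $y\in\{0,1\}^n$ and $Y\subseteq\{0,1\}^n$, label the order as follows. At $x$, the atom $s$ holds and the $p_i$ spell $y$. At $t_z$, the $p_i$ spell $z$, and $q$ holds iff $z\in Y$. Everything else is false. Then $\varphi_n$ holds at $x$ iff $y\in Y$.

In a separated equivalent, the strictly past parts have fixed values at $x$. The values of the outermost $\mathsf U$-formulas in the strictly future parts depend only on $Y$. These values must distinguish all $2^{2^n}$ sets $Y$, so there are at least $2^n$ such formulas. This completes the proof of Theorem 1. ∎

*Proof of Corollary 2.* On words, replace all $\mathsf K^\pm$-formulas by $\bot$. For part 1, separate $\varphi$ and replace the outermost $\mathsf S$-formulas by $\bot$. For part 2, put $\chi=\varphi\wedge\neg(\top\,\mathsf S\,\top)$, separate $\chi\vee(\top\,\mathsf S\,\chi)$, and replace the outermost $\mathsf U$-formulas by $\bot$. ∎

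## 5. Proof of Theorem 3

Fix a counter-free automaton with state set $Q$, where $|Q|=N$, and an input word $a_0a_1\cdots$. Counter-freeness gives $p\cdot u^N=p\cdot u^{N+1}$ for all $p$ and $u$. We identify a letter with the map it induces on $Q$, and write $[N]=\{1,\dots,N\}$.

A *signal* assigns to each position an object coded by $O(N\log N)$ bits, each defined by a formula. The current letter is a signal whose bits are disjunctions of formulas $\delta_{p,q}$. By disjunctive normal form, any pointwise function of boundedly many signals costs size $2^{O(N\log N)}$ and height $O(N\log N)$. We freely use Next, non-strict Until, $\mathsf F$ and $\mathsf G$.

### 5.1 Transporting equivalence classes

For an equivalence relation $E$ on $Q$ and a word $u$, let
$$u^{-1}E=\{(p,q):(p\cdot u,\,q\cdot u)\in E\}.$$
Form a graph on the equivalence relations, with an edge $E\xrightarrow{a}E'$ whenever $E=a^{-1}E'$. Such an edge induces an injection $Q/E\to Q/E'$ that sends the class of $p$ to the class of $p\cdot a$.

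A closed walk at $E$ induces an injection $f$ of $Q/E$ into itself with $f^N=f^{N+1}$. Hence $f$ is the identity. It follows that, within a strongly connected component, walks induce bijections that depend only on their endpoints.

In each component, number the classes of one vertex by distinct elements of $[N]$, and transfer the numbering along these bijections. We obtain maps $\nu_E:Q\to[N]$ with kernel $E$. For each edge $e=(E\xrightarrow{a}E')$, choose a permutation $\pi_e$ of $[N]$ such that
$$\nu_{E'}(p\cdot a)=\pi_e(\nu_E(p))\quad\text{for all }p.$$
For edges inside a component we can and do choose the identity.

Let $(E_t)$ be a signal of equivalence relations. Call $t$ a *break* if $E_t\ne a_t^{-1}E_{t+1}$. Let $t^+$ be the first break at or after $t$, or $\infty$ if there is none.

The triples $e_s=(E_s,a_s,E_{s+1})$ with $t\le s<t^+$ form a walk. Let $\Pi_t$ be the composition of its permutations, in order. Only finitely many of them differ from the identity. Then
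$$\nu_{E_u}(p\cdot a_t\cdots a_{u-1})=\Pi_t(\nu_{E_t}(p))\tag{8}$$
holds for $u=t^+$ if $t^+$ is finite, and for all large $u$ otherwise.

**Lemma 8.** *The signal $(\Pi_t)$ is definable from $(E_t)$ with additional size $2^{O(N\log N)}$, depth $O(1)$ and height $O(N\log^2N)$.*

*Proof.* List the components in topological order as $C_1,\dots,C_m$, where $m\le N^N$. A walk leaves each component at most once, and leaves components in this order. Let $\pi_{t,i}$ be the permutation of the edge by which the walk from $t$ leaves $C_i$, or the identity if there is no such edge.

Each bit of $\pi_{t,i}$ is determined by one non-strict Until, which says: there is no break up to and including some position $s$ at which $e_s$ leaves $C_i$ and this bit of $\pi_{e_s}$ differs from that of the identity. These formulas are built in parallel for all $i$.

Now $\Pi_t$ is the composition of $\pi_{t,1},\dots,\pi_{t,m}$ in this fixed order. Compute it by a balanced tree with $O(N\log N)$ layers. Composing two permutations given as tables takes polynomial size, height $O(\log N)$ and no modalities. ∎

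### 5.2 Deciding whether two runs merge

Let $\mu_t$ be the set of pairs of states whose runs from position $t$ eventually coincide. It is an equivalence relation, and $\mu_t=a_t^{-1}\mu_{t+1}$.

**Lemma 9.** *The signal $(\mu_t)$ is definable with size $2^{O(N\log N)}$, depth $O(N)$ and height $O(N^2\log^2N)$.*

*Proof.* For $i=0,\dots,N$ we construct a signal $E=E^{(i)}$ such that, for all $t$:

(a) $E_t\subseteq a_t^{-1}E_{t+1}$;

(b) $E_t\subseteq\mu_t$;

(c) $E_t=\mu_t$, or $E_t$ has at most $N-i$ classes.

Start with equality. Given $E$, define the next signal by
$$E'_t=\begin{cases}(a_t\cdots a_u)^{-1}E_{u+1}&\text{if }u=t^+<\infty,\\ E_t&\text{if }t^+=\infty.\end{cases}$$

Condition (b) is preserved, and (a) gives $E_t\subseteq E'_t$. If $t$ is not a break, then $E'_t=a_t^{-1}E'_{t+1}$. If $t$ is a break, then $E'_t=a_t^{-1}E_{t+1}\subseteq a_t^{-1}E'_{t+1}$. So (a) is preserved.

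For (c), suppose first that $t^+=\infty$. Then $E_t=(a_t\cdots a_{u-1})^{-1}E_u$ for every $u\ge t$. This relation contains every pair that merges, so $E'_t=E_t=\mu_t$.

Otherwise let $u=t^+$. Then $E_u\subsetneq a_u^{-1}E_{u+1}\subseteq\mu_u$. So $E_u$ has at most $N-i$ classes, and $a_u^{-1}E_{u+1}$ has at most $N-i-1$. Taking inverse images does not increase the number of classes. Hence (c) holds for $E'$.

For $i=N$, condition (c) forces $E=\mu$.

It remains to define $E'$ from $E$. One Until tests whether $u=t^+$ is finite, and one Until per bit fetches the triple $(E_u,a_u,E_{u+1})$. By (8), $E_t$ and $\Pi_t$ then determine the $E_u$-class of $p\cdot a_t\cdots a_{u-1}$ for every $p$. By (a), this determines its class under $a_u^{-1}E_{u+1}$. So $E'_t$ is a pointwise function of these signals. Each of the $N$ rounds therefore stays within the bounds of Lemma 8. ∎

### 5.3 Acceptance

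**Infinite words.** Turn a state $q$ into a sink. The automaton stays counter-free, because a cycle through any other state avoids $q$. In the modified automaton, $p$ merges with $q$ from position $t$ exactly when the original run from $p$ at $t$ visits $q$. So Lemma 9 gives a formula $V_{p,q}$ expressing this.

Apply Lemma 8 to the signal $\mu$ of the original automaton, which has no breaks. Let $q_0,q_1,\dots$ be the run on the input. By (8), $\nu_{\mu_t}(q_t)$ is eventually equal to $\Pi_0(\nu_{\mu_0}(q_0))$. We claim that the run visits $q$ infinitely often iff the following holds at position $0$:
$$\bigvee_{\ell\in[N]}\Big(\Pi(\nu_\mu(q_0))=\ell\ \wedge\ \mathsf F\mathsf G\bigwedge_{p\in Q}\big(\nu_\mu(p)=\ell\to V_{p,q}\big)\Big).$$

Indeed, for large $t$ and the correct $\ell$, the states numbered $\ell$ are exactly those that merge with $q_t$. If the run visits $q$ infinitely often, all of them satisfy $V_{p,q}$. If it does not, then $p=q_t$ violates $V_{p,q}$ for all large $t$.

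A Muller condition is a Boolean function of these $N$ formulas. It adds size $2^{O(N)}$ and height $O(N)$.

**Finite words.** Add two sinks, *yes* and *no*. Add a letter $\#$ that sends the accepting states of $Q$ to *yes* and the other states of $Q$ to *no*. The result is counter-free. A word $w$ is accepted iff $(q_0,\textit{yes})\in\mu_0$ on $w\#^\omega$, and Lemma 9 expresses this.

Every subformula has a constant value on the suffix $\#^\omega$. To evaluate the formula on $w$ itself, translate it recursively. Replace $\alpha\,\mathsf U\,\beta$ by $\alpha'\,\mathsf U\,\beta'$ if $\beta$ is false on $\#^\omega$, and by $(\alpha'\,\mathsf U\,\beta')\vee\neg(\top\,\mathsf U\,\neg\alpha')$ otherwise. Atoms involving the new states become constants. This changes size and height by constant factors and does not increase the depth.

In both cases the height is $O(N^2\log^2N)$, which gives the stated length. ∎

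## 6. What remains open

Measured by the number of subformulas, the cost of separation is $2^{\Theta(n)}$. Measured by length, it is singly exponential, but the exponent is determined only to lie between $\Omega(n)$ and $O(n^2)$.

We do not claim that the length bound of Theorem 3 is optimal. Unlike the translation of [3], ours is not designed to place the formula in the syntactic class matching the automaton's acceptance condition.
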